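\documentclass{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{enumerate}

\newcommand{\R}{\mathbb{R}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\Lie}{\mathcal{L}}
\newcommand{\tO}{\widetilde{O}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\norm}[1]{\lVert#1\rVert}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defin}[thm]{Definition}
\numberwithin{equation}{section}

\begin{document}

\title[Compactly supported H\"older solutions of ideal MHD]{Solutions of ideal MHD with compact support in space-time up to the Onsager exponent}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct weak solutions of three-dimensional ideal magnetohydrodynamics which have compact support in space-time, carry a non-trivial magnetic field, conserve neither total energy nor cross helicity, and belong to $C^\gamma$ for every $\gamma<1/3$. More generally, the H\"older exponents $\alpha\le\beta$ of the velocity and the magnetic field can be arbitrary subject to $2\alpha+\beta<1$. This condition is sharp up to the endpoint. The magnetic field is made to vanish in finite time by stretching it along a Peano curve.
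\end{abstract}

\maketitle

\section{Introduction}

The equations of ideal magnetohydrodynamics (MHD) describe an incompressible fluid with no viscosity and perfect electrical conductivity. The velocity $u$ carries the magnetic field $B$, which acts back on the fluid through the Lorentz force. In three dimensions, smooth solutions keep the total energy, the cross helicity and the magnetic helicity constant. For weak solutions these quantities behave differently. Magnetic helicity is conserved as soon as $u,B\in L^3$ \cite{KL}, whereas the other two are protected only above the Onsager exponent $1/3$ \cite{CKS}.

Faraco, Lindberg and Sz\'ekelyhidi \cite[Theorem 1.1]{FLS} found bounded weak solutions on $\R^3\times\R$ with compact support and non-trivial $u$ and $B$, for which both total energy and cross helicity vary in time. Such a solution creates its magnetic field from nothing and later destroys it. Conservation of energy forbids this in $C^\gamma$ for $\gamma>1/3$. We show that it happens for all $\gamma<1/3$, and that the magnetic field can be much smoother if the velocity is rougher.

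\begin{thm}\label{t:main}
Let $0<\alpha\le\beta$ and $2\alpha+\beta=1$. There is a weak solution $(u,B)$ of ideal MHD with compact support in $\R^3\times\R$ such that
\[
u\in C^{\alpha'}(\R^3\times\R)\ \text{ for all }\alpha'<\alpha,\qquad
B\in C^{\beta'}(\R^3\times\R)\ \text{ for all }\beta'<\beta,
\]
and such that, for $t$ near $0$, $u=B$ is a smooth steady field which does not vanish identically. In particular, neither total energy nor cross helicity is conserved.
\end{thm}

For $\alpha=\beta=1/3$ we obtain a single solution which lies in $C^\gamma$ for every $\gamma<1/3$. By scaling and translation, the support can be placed in any non-empty open subset of space-time, also on the torus. Together with the conservation criterion of \cite{CKS}, the theorem gives the following dichotomy.

\begin{cor}\label{c:sharp}
Let $0<\alpha\le\beta<1$ and $2\alpha+\beta\ne1$. A compactly supported weak solution in $C^\alpha\times C^\beta$ which conserves neither total energy nor cross helicity exists if and only if $2\alpha+\beta<1$.
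\end{cor}

We do not decide what happens at the critical exponents themselves. Nor do we treat the region $\alpha\ge1/3$, $\alpha+2\beta<1$, where the velocity is the smoother field and \cite{CKS} gives no obstruction.

Convex integration entered fluid dynamics with the work of De Lellis and Sz\'ekelyhidi \cite{DLS09,DLS13}, and it led to Isett's proof of Onsager's conjecture \cite{Ise}. H\"older continuous Euler flows with compact support in space were constructed in \cite{IO,EPP1}. For MHD, unbounded solutions with varying magnetic helicity appear in \cite{BBV,FLS2}, and \cite{FLS2} also contains bounded solutions with non-zero helicity. Miao, Nie and Ye \cite{MNY} reached all exponents below $1/3$ in the $2\frac12$-dimensional class, where the fields do not depend on $x_3$. Enciso, Pe\~nafiel-Tom\'as and Peralta-Salas \cite{EPP2} constructed three-dimensional solutions of class $C^{1/200}$ with compact support in space. The result closest to ours is due to Giardi and Sz\'ekelyhidi \cite{GS1,GS2}. They obtain non-conservative solutions in $C^\alpha\times C^\beta$ on the torus for
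\[
\alpha<1/3,\qquad \beta<1/2,\qquad 2\alpha+\beta<1,
\]
with a magnetic field which vanishes nowhere and has non-zero helicity. Theorem \ref{t:main} gives compact support in both space and time at these exponents, and it does not require $\beta<1/2$. Our solutions necessarily have zero magnetic helicity.

The proof has a kinematic and a dynamic part. The kinematic part starts from the observation behind the Sakharov--Zeldovich problem and its solution by Freedman \cite[\S III.3]{AK}: a field whose lines encircle the axis of a tube becomes weak when the tube is stretched. (Exponential decay under a time-periodic flow was recently obtained in \cite{NF}.) We let the axis run through the approximations of a Peano curve, in the spirit of the ``Peano snake'' of Alberti, Crippa and Mazzucato \cite{ACM}. The field then disappears in finite time, within a bounded region. For $\beta>1/3$ this has no $2\frac12$-dimensional counterpart. Indeed, in that case $\alpha+2\beta>1$, and a passive scalar with the regularity of $B$ would conserve its $L^2$ norm.

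The dynamic part turns each stretching step into an exact solution. As in \cite{EPP2}, we keep the induction equation exact by perturbing with volume-preserving diffeomorphisms. From \cite{GS1,GS2} come the use of flows of divergence-free fields, the charts adapted to the two commuting transport operators, and the division of each step into a linear and an oscillatory deformation. The separation of waves by oscillating cutoffs and a linear corrector is due to Giri and Radu \cite{GR}, building on \cite{CL}. The repeated absorption of lower order errors goes back to K\"all\'en \cite{Kal}. To reach compact support we adapt the charts to a direction field of $B$ instead of $B$ itself, and we use travelling cutoffs, for which the corrector is local. These points are explained in \S\ref{s:discussion}.

\section{The ideal MHD system}

We consider on $\R^3\times\R$ the equations
\begin{align}
&\F(u,B)+\nabla p=0,\qquad \F(u,B):=\partial_tu+\nabla\cdot(u\otimes u-B\otimes B),\label{e:mom}\\
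&\partial_tB+\nabla\times(B\times u)=0,\label{e:ind}\\
&\nabla\cdot u=\nabla\cdot B=0.\notag
\end{align}
A continuous pair $(u,B)$ is a weak solution if these hold in the sense of distributions, with \eqref{e:mom} tested against divergence-free fields. Every smooth divergence-free field $B_0(x)$ gives a steady solution $u=B=B_0$.

The symbols $\nabla$ and $D$ refer to the space variables, and the divergence of a matrix is taken row by row. For a vector $g$ we set $J(g)_{ij}=\epsilon_{ijk}g_k$, so that $J(g)k=k\times g$ and $\nabla\cdot J(g)=\nabla\times g$. A vector field $Y$ is identified with the derivation $Y\cdot\nabla$, which acts on Cartesian components. With
\[
T:=\partial_t+u\cdot\nabla,
\]
equation \eqref{e:ind} for smooth divergence-free fields reads $[T,B]=0$.

\subsection{Conserved quantities}

The total energy is $\frac12\int(|u|^2+|B|^2)\,dx$ and the cross helicity is $\int u\cdot B\,dx$. We recall the criterion of Caflisch, Klapper and Steele \cite{CKS}.

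\begin{prop}\label{p:cks}
Let $(u,B)\in C^\alpha\times C^\beta$ be a compactly supported weak solution. Cross helicity is conserved if $2\alpha+\beta>1$ and $3\beta>1$. Total energy is conserved if $\alpha+2\beta>1$ and $3\alpha>1$.
\end{prop}

\begin{proof}
Let $f_r$ denote mollification in space at scale $r$, and put $\mathcal C(f,g)=(f\otimes g)_r-f_r\otimes g_r$. Then
\[
\frac d{dt}\int u_r\cdot B_r=\int\big(\mathcal C(u,u)-\mathcal C(B,B)\big):DB_r+\big(\mathcal C(B,u)-\mathcal C(u,B)\big):Du_r .
\]
By the commutator estimate of \cite{CET}, this is at most $C(r^{2\alpha+\beta-1}+r^{3\beta-1})$ in absolute value. For the energy, interchange $Du_r$ and $DB_r$.
\end{proof}

Corollary \ref{c:sharp} follows. If $\alpha\le\beta$ and $2\alpha+\beta>1$, then also $3\beta>1$, and cross helicity is conserved. If $2\alpha+\beta<1$, we increase both exponents by the same amount and apply Theorem \ref{t:main}.

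From now on $\alpha$ and $\beta$ are fixed as in Theorem \ref{t:main}. Thus $1/3\le\beta<1$.

\subsection{Subsolutions and their scales}

Let $G$ be the group of the four diagonal matrices in $SO(3)$. It fixes no non-zero vector, and it acts freely away from the coordinate axes. A scalar, vector or matrix field is called \emph{equivariant} if it is preserved by the natural action of $G$. Put $Q=[4,5]^3$. Fix a connected, $G$-invariant, finite union of open balls $\Omega_0\supset Q$ whose distance from the axes is at least $4$. We write $\Omega_a$ for its open $a$-neighbourhood.

\begin{defin}
A \emph{subsolution} is a tuple $(u,Z,b,N)$ of smooth equivariant fields on $\R^3\times\R$ such that, with $B:=bZ$ and for some smooth $p$,
\[
\nabla\cdot u=\nabla\cdot B=0,\qquad [T,Z]=0,\qquad Tb=0,\qquad \F(u,B)+\nabla p=\nabla\cdot N .
\]
Here $Z$ is a vector, $b$ is a scalar, and the stress $N$ is a matrix which need not be symmetric.
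\end{defin}

Every subsolution satisfies \eqref{e:ind}. We measure regularity by Gevrey bounds along vector fields. Let $\X$ be a finite family of vector fields. A \emph{word} of length $|I|=k\ge0$ is a product $X_I=X_1\cdots X_k$ of members of $\X$. We put
\[
\norm f_\X:=\sup_I\frac{\sup|X_If|}{|I|!^2}.
\]
The family obtained by dividing all members by $M$ is denoted by $\X/M$, and the family of coordinate derivatives by $\partial$. We call $f$ \emph{Gevrey bounded} if $\norm f_{\partial/C}\le C$, with $C$ independent of all scales and base points. All bump functions, cutoffs and periodic profiles below are taken from this Gevrey class. The rules for these norms are collected in Appendix \ref{s:app}.

\begin{defin}\label{d:scales}
Let $0<\ell<1$, $\Gamma=\log(1/\ell)$ and $\ell\le\tau\le\sigma\le\Gamma^{-4}$. A subsolution \emph{has scales} $(\ell,\tau,\sigma)$ if
\[
\norm{\tau Du}_\X,\ \norm{\sigma DZ}_\X,\ \norm{\sigma DB}_\X,\ \norm b_\X\le1,
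\quad\text{where }\X=\{\ell\partial_1,\ell\partial_2,\ell\partial_3,\tau T,\sigma Z\}.
\]
\end{defin}

\section{Discussion of the convex integration scheme}\label{s:discussion}

The dynamic part of the proof is the following theorem. It assumes no lower bound on $|B|$.

\begin{thm}\label{t:dyn}
For each $\delta>0$ the following holds if $\ell$ is small enough. Let $(u,Z,b,N)$ be a subsolution with scales $(\ell,\tau,\sigma)$ such that
\begin{gather*}
|u|,|Z|\le1,\qquad |Z|\ge2\ell/\sigma\ \text{ on }\Omega_3\times\R,\\
\norm N_\X\le\ell^\delta(\ell/\tau)^2,\qquad \supp N\subset\overline{\Omega_0}\times[t_0,t_1].
\end{gather*}
Then there is a weak solution $(u^*,B^*)$ which equals $(u,B)$ outside $\overline{\Omega_1}\times[t_0-C\Gamma\tau,t_1+C\Gamma\tau]$ and satisfies
\[
\norm{u^*-u}_{C^{\alpha'}(\R^4)}\le C_{\alpha'}\frac{\ell^{1-\alpha}}\tau,\qquad
\norm{B^*-B}_{C^{\beta'}(\R^4)}\le C_{\beta'}\frac{\ell^{1-\beta}}\sigma
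\]
for all $\alpha'<\alpha$ and $\beta'<\beta$. The constants do not depend on the subsolution or its scales.
\end{thm}

It is obtained by iterating the next proposition.

\begin{prop}\label{p:step}
For each $0<\eta\le\alpha/4$ there is $\ell_*(\eta)>0$ with the following property. Let $(u,Z,b,N)$ be a subsolution with scales $(\ell,\tau,\sigma)$, where $\ell\le\ell_*(\eta)$. Assume, for some $a\in[0,1]$, that
\begin{gather}
|u|,|Z|\le2,\qquad |Z|\ge\ell/\sigma\ \text{ on }\Omega_3\times\R,\label{e:pointwise}\\
\norm N_\X\le\ell^{2\beta\eta}(\ell/\tau)^2,\qquad \supp N\subset\overline{\Omega_a}\times[t_0,t_1].\notag
\end{gather}
Put $L=\ell^{-\eta}$. Then there is a subsolution $(u',Z',b',N')$ with scales
\[
\ell'=L^{-1}\ell,\qquad \tau'=L^{\alpha-1-2\eta}\tau,\qquad \sigma'=L^{\beta-1}\sigma
\]
such that:
\begin{enumerate}[\upshape(i)]
\item $\norm{N'}_{\X'}\le(\ell')^{2\beta\eta}(\ell'/\tau')^2$, where $\X'$ is the family of the new subsolution.
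\item $N'$, $u'-u$, $Z'-Z$ and $B'-B$ are supported in $\overline{\Omega_{a+\Gamma^{-2}}}\times[t_0-\Gamma\tau,t_1+\Gamma\tau]$.
\item $|w|+\ell'|\nabla_{x,t}w|$ is at most $\Gamma^{-2}\ell/\tau$ for $w=u'-u$, and at most $\Gamma^{-2}\ell/\sigma$ for $w=Z'-Z$ and $w=B'-B$.
\end{enumerate}
\end{prop}

We describe the step in units where $\ell=\tau=\sigma=1$ and the stress has size $\varepsilon^2$. The stress is cancelled by displacing the fluid along waves $\xi\cos(\lambda\phi)$ with $|\xi|\lesssim\varepsilon$ and $T\phi=Z\phi=0$. This leaves an error of size $\varepsilon/\lambda+\varepsilon^4$. There are only two independent phases, so the waves have to be kept apart by cutoffs. The cutoffs produce an oscillating stress of size $\varepsilon^2$, which is removed by solving the linearised equations.

Compact support causes two difficulties. First, if the cutoffs oscillate only in time, then the pressure in the linearised equations is non-local. We let them oscillate in space as well. The linearised equations can then be solved to any order by pointwise formulas. Secondly, a deformation may change the angular momentum, which obstructs the existence of a compactly supported symmetric stress. Equivariance removes this obstruction. Finally, since we propagate Gevrey bounds, there is no loss of derivatives and no mollification is needed.

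\begin{proof}[Proof of Theorem \ref{t:dyn}, assuming Proposition \ref{p:step}]
For integers $k\ge4/\alpha$ choose a decreasing sequence $l_k\le\min\{\ell_*(1/k),e^{-k}\}$. Set $\eta(\ell)=1/k$ for $l_{k+1}<\ell\le l_k$. For small $\ell$ we have $2\beta\eta(\ell)\le\delta$. Starting from the given subsolution, apply Proposition \ref{p:step} repeatedly, with $\eta_q=\eta(\ell_q)$ at step $q$. Since $\eta_{q+1}\le\eta_q$, conclusion (i) implies the next hypothesis on the stress.

We have $L_q\ge e$, so $\Gamma_q\ge\Gamma_0+q$ and $\sum\Gamma_q^{-2}\le1$. The ratios $\ell_q/\tau_q$ and $\ell_q/\sigma_q$ are at most $1$ and decrease to $0$. Hence (ii) and (iii) preserve \eqref{e:pointwise} and the condition $a\le1$, and $N_q\to0$ uniformly. Moreover $\tau_q\le\tau_0(\ell_q/\ell_0)^{2/3}$, which gives $\sum\Gamma_q\tau_q\le C\Gamma_0\tau_0$.

Let $\epsilon>0$. Since $\eta(\ell)\to0$ as $\ell\to0$, both $L_q$ and $\prod_{j<q}L_j^{2\eta_j}$ are at most $C_\epsilon\ell_q^{-\epsilon}$, uniformly in $\ell_0$. Interpolation in (iii) yields
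\begin{align*}
\norm{u_{q+1}-u_q}_{C^{\alpha'}}&\le C\frac{\ell_q}{\tau_q}\ell_{q+1}^{-\alpha'}\le C_\epsilon\frac{\ell_0^{1-\alpha}}{\tau_0}\ell_q^{\alpha-\alpha'-2\epsilon},\\
\norm{B_{q+1}-B_q}_{C^{\beta'}}&\le C\frac{\ell_q}{\sigma_q}\ell_{q+1}^{-\beta'}\le C_\epsilon\frac{\ell_0^{1-\beta}}{\sigma_0}\ell_q^{\beta-\beta'-\epsilon}.
\end{align*}
These bounds are summable for small $\epsilon$. The uniform limit of $(u_q,B_q)$ is the required solution.
\end{proof}

\section{Potentials and charts}\label{s:tools}

In this section and the next, the subsolution is as in Proposition \ref{p:step} and $\ell$ is small. For $X\in\X$ we have $D(Xf)=X(Df)+Df\,DX$, where $DX$ is $0$, $\tau Du$ or $\sigma DZ$. Lemma \ref{l:gevrey}(ii) therefore gives
\begin{equation}\label{e:grad}
\norm{D(X_If)}_{\X/C}\le C^{|I|}|I|!^2\norm{Df}_\X .
\end{equation}

\subsection{Symmetric stresses}

We begin with a variant of the constructions in \cite{Bog,IO}.

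\begin{lem}\label{l:sym}
Let $F$ be a smooth equivariant matrix field supported in $\overline{\Omega_a}\times[s_0,s_1]$, where $0\le a\le2$. Put $h=\Gamma^{-3}$. There is a symmetric equivariant field $R$, supported in $\overline{\Omega_{a+2h}}\times[s_0,s_1]$, such that $\nabla\cdot R=\nabla\cdot F$ and, for $M\ge1$,
\[
\norm R_{\X/(\Gamma^CM)}\le\Gamma^CM\norm F_{\X/M}.
\]
\end{lem}

\begin{proof}
Write $F=F^{\rm sym}+J(g)$. The vector $\int g\,dx$ is fixed by $G$, so it is zero. Suppose that $g=\nabla\cdot P$ for a matrix field $P$. Then
\[
R_{il}=F^{\rm sym}_{il}+\epsilon_{ijk}\partial_jP_{kl}+\epsilon_{ljk}\partial_jP_{ki}
\]
is symmetric and has the same divergence as $F$. Averaging over $G$ makes it equivariant. It remains to find $P$ and to estimate $DP$.

Let $\varphi_r$ be a standard mollifier supported in $|x|\le r$, and let $\psi_r(x)=x\varphi_r(x)/r$. Then $\partial_r\varphi_r=-\nabla\cdot\psi_r$. Take a lattice partition of unity $\{\chi_m\}$ at scale $h$, whose supports have diameter at most $h$, and fix $x_*\in\Omega_0$. Whenever $\supp\chi_m$ meets $\overline{\Omega_a}$, join $x_*$ to a point of the intersection by a path in $\overline{\Omega_a}$ of length at most $C$. Let $\gamma_{m,y}$ be this path followed by the segment to $y$, and put
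\[
\mathcal K(x,y)=-\sum_m\chi_m(y)\int_{\gamma_{m,y}}\varphi_h(x-z)\,dz .
\]
For $y\in\overline{\Omega_a}$ we have $\nabla_x\cdot\mathcal K=\varphi_h(x-y)-\varphi_h(x-x_*)$. Since $\int g=0$, the field
\[
P_{kl}=\int_0^h(\psi_r)_l*g_k\,dr+\int\mathcal K_l(x,y)g_k(y,t)\,dy
\]
satisfies $\nabla\cdot P=g$, and it has the required support.

For $X\in\X$ let $\bar X$ be the vector field in the variables $(x,y,t)$ which moves both $(x,t)$ and $(y,t)$ along $X$. Integration by parts gives
\[
X\int H(x,y,t)\,dy=\int\big(\bar X+(\nabla\cdot X)(y,t)\big)H\,dy .
\]
Normalise $\norm g_{\X/M}\le1$. By \eqref{e:grad} with $f=x$, we have $|\bar X_I(x-y)|\le C^{|I|}|I|!^2|x-y|$. Thus $(x-y)/r$ obeys uniform bounds on the support of $\psi_r(x-y)$, and Lemma \ref{l:gevrey} applies uniformly in $r$. Placing $D$ either on the kernel or on $g$, we get
\[
\norm{D(\psi_r*g)}_{\X/(CM)}\le C\min\{1/r,M/\ell\}.
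\]
The integral of this bound over $(0,h)$ is at most $C(M+\Gamma)$.

For the second term of $P$, we claim that $|X_Ix|\le C^{|I|+1}|I|!^2$ on $\Omega_3\times\R$. If $X_I$ contains a spatial derivative, this follows from \eqref{e:grad}. Otherwise $X_Ix$ is an equivariant vector field. It then vanishes at $x=0$, and \eqref{e:grad} bounds its gradient. This proves the claim. Since $\norm{D_x\mathcal K}_{h\partial/C}\le Ch^{-4}$, Lemma \ref{l:gevrey} bounds the contribution of $\mathcal K$ with the loss of a fixed power of $\Gamma$.
\end{proof}

\subsection{Normalisation and charts}

Until the end of \S\ref{s:step} we use the variables $x/\ell$, $t/\tau$ and the fields $\tau u/\ell$, $\sigma Z/\ell$, $\sigma B/\ell$, $\tau^2N/\ell^2$. We keep the old names for them and for the dilated sets $\Omega_a$. Thus $\X=\{\partial_1,\partial_2,\partial_3,T,Z\}$, the norms of $Du$, $DZ$, $DB$ and $b$ are at most $1$, and $|Z|\ge1$ on $\Omega_3\times\R$. The momentum operator becomes
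\[
\F(u,B)=\partial_tu+\nabla\cdot(u\otimes u-\kappa B\otimes B),\qquad \kappa=(\tau/\sigma)^2\le1 .
\]
The fields $u$ and $Z$ themselves may now be very large.

\begin{lem}\label{l:chart}
There is an absolute constant $r_0>0$ with the following property. Let $P=(x_P,t_P)\in\Omega_3\times\R$, and let $e_1,e_2,e_3$ be an orthonormal basis with $e_3=Z(P)/|Z(P)|$. Then
\[
y\mapsto\exp(y_3Z+y_4T)(x_P+y_1e_1+y_2e_2,t_P),\qquad |y|<r_0,
\]
defines coordinates in which $Z=\partial_{y_3}$ and $T=\partial_{y_4}$. The matrix $E$ with columns $\partial_{y_1}x$, $\partial_{y_2}x$, $Z/|Z(P)|$ is Gevrey bounded in $y$ and lies within $1/100$ of $(e_1,e_2,e_3)$. On the chart, for $M\ge1$,
\begin{equation}\label{e:equiv}
\norm f_{\X/(CM)}\le\norm f_{\partial_y/M},\qquad \norm f_{\partial_y/(CM)}\le\norm f_{\X/M}.
\end{equation}
\end{lem}

\begin{proof}
For $z\in\R^3$ with $|z|<1$ put $\pi(z,s,t)=\exp(sZ+tT)P+(z,0)$. For a function $f$ put $f^\flat=f\circ\pi-f\circ\pi|_{z=0}$. Since $T$ and $Z$ commute, $\pi$ maps the fields
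\[
\partial_{z_i},\qquad \hat T=\partial_t+u^\flat\cdot\nabla_z,\qquad \hat Z=\partial_s+Z^\flat\cdot\nabla_z
\]
to $\partial_i$, $T$ and $Z$. Moreover
\[
\hat Tf^\flat=(Tf)^\flat,\quad \hat Zf^\flat=(Zf)^\flat,\quad \partial_{z_i}f^\flat=(\partial_if)\circ\pi,\quad |f^\flat|\le\sup|Df| .
\]
By \eqref{e:grad}, a word of length $k$ in these five fields, applied to $u^\flat$ or $Z^\flat$, is bounded by $C^{k+1}k!^2$. Solving for $\partial_t$ and $\partial_s$ and using Lemma \ref{l:gevrey}(ii), we see that $u^\flat$ and $Z^\flat$ are Gevrey bounded in $(z,s,t)$.

Let $\zeta(z,s,t)$ be the $z$-component of $\exp(s\hat Z+t\hat T)(z,0,0)$. By Lemma \ref{l:gevrey}(iv) it is Gevrey bounded on a fixed neighbourhood of the origin. The flows preserve $Z$. Hence, at $(z,s,t)=(y_1e_1+y_2e_2,y_3,y_4)$,
\[
E=D_z\zeta\,\Big(e_1,\ e_2,\ e_3+\frac{Z^\flat(z,0,0)}{|Z(P)|}\Big).
\]
This proves the assertions about $E$ for small $r_0$. For fixed $y_4$, the matrix $E$ is the differential of $x$ with respect to $(y_1,y_2,|Z(P)|y_3)$. These variables range over a convex set, so the map is an embedding.

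Finally, $\partial_i$ is the combination of $\partial_{y_1}$, $\partial_{y_2}$ and $|Z(P)|^{-1}\partial_{y_3}$ whose coefficients are entries of $E^{-1}$. Lemma \ref{l:gevrey}(ii) gives the first inequality in \eqref{e:equiv}. Applying this inequality to $E$ and using the lemma once more gives the second.
\end{proof}

\begin{lem}\label{l:cells}
There is a $G$-invariant, locally finite family of such charts, with compact subsets $U_j$ called \emph{cells}, and an absolute constant $c_0$, with the following properties. We write $j'\sim j$ if $j'\ne j$ and $U_{j'}$ meets $U_j$.
\begin{enumerate}[\upshape(i)]
\item There are functions $\chi_j$, supported in $U_j$ and permuted by $G$, with $\norm{\chi_j}_{\X/C}\le C$ and $\sum\chi_j^2=1$ on $\Omega_2\times\R$.
\item If $j'\sim j$, then $U_j$ lies in the chart with index $j'$.
\item There are $G$-invariant colours $c(j)\in\{1,\dots,c_0\}$ such that, for each $j$, the cells in $\{j\}\cup\{j':j'\sim j\}$ have different colours.
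\item In the original variables, each cell has spatial diameter at most $5\Gamma^{-4}$ and duration at most $\tau$.
\end{enumerate}
\end{lem}

\begin{proof}
Define the distance of two points as the infimum of the times needed to join them with velocity $\sum_{X\in\X}v_XX$, where $\sum v_X^2\le1$. This distance is $G$-invariant. In a chart, $\X$ and $\partial_y$ are bounded combinations of each other. So on $|y|<r_0/2$ the distance is comparable to the Euclidean one, and the chart contains a ball of fixed radius about its centre. By \eqref{e:pointwise}, sets of diameter at most $1$ satisfy (iv). In particular, distinct points of an orbit in $\Omega_3\times\R$ are far apart.

Fix a small absolute constant $r$. Take a maximal $G$-invariant $r$-separated subset of $\Omega_3\times\R$, and choose charts at its points equivariantly. Let $\tilde\chi_j$ be a fixed bump function of $y$ which equals $1$ on the ball of radius $r$ about the centre and is supported in $U_j=\{|y|\le Cr\}$. Then $\sum\tilde\chi_j^2\ge1$ on $\Omega_3\times\R$. Keep the cells which meet $\Omega_2\times\R$, and put $\chi_j=\tilde\chi_j/(\sum_i\tilde\chi_i^2)^{1/2}$.

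For small $r$, properties (ii) and (iv) hold. Counting volumes in a chart bounds the number of cells within two steps of a given one. This gives the estimate in (i), and a greedy colouring of the orbits gives (iii).
\end{proof}

\subsection{Potentials for deformations}

For a vector potential $A$ set
\[
\Lie_TA=TA+(Du)^\top A,\qquad \Lie_BA=B\cdot\nabla A+(DB)^\top A .
\]
These are the Lie derivatives of $A$ as a one-form, so $[Y,\nabla\times A]=\nabla\times\Lie_YA$ for $Y\in\{T,B\}$. Define
\[
\M(A_T,A_B)=J(\Lie_TA_T-\kappa\Lie_BA_B)+2Du\,J(A_T)-2\kappa\,DB\,J(A_B).
\]
If $w_Y=\nabla\times A_Y$ for $Y\in\{T,B\}$, then
\begin{equation}\label{e:increment}
\F(u+w_T,B+w_B)-\F(u,B)=\nabla\cdot\big(\M(A_T,A_B)+w_T\otimes w_T-\kappa\,w_B\otimes w_B\big).
\end{equation}
Indeed, $Tw_T+w_T\cdot\nabla u=[T,w_T]+2w_T\cdot\nabla u$ and $w_T\cdot\nabla u=\nabla\cdot(Du\,J(A_T))$. The magnetic terms are treated in the same way.

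Let $V=\nabla\times A$ have compact support, and let $\Phi_s$ be its flow at frozen time, regarded as a diffeomorphism of $\R^4$. By \emph{deforming along $V$} we mean replacing $T$, $Z$, $b$ and $B$ by their push-forwards under $\Phi_1$. This preserves the divergence constraints and the relations $B=bZ$, $[T,Z]=0$ and $Tb=0$. We write $w_Y=\Phi_{1*}Y-Y$, so that $w_T$ is the change of velocity.

\begin{lem}\label{l:deform}
Put $Y_s=\Phi_{s*}[Y,V]$. For $Y\in\{T,Z,B\}$ we have $w_Y=\int_0^1Y_s\,ds$. For $Y\in\{T,B\}$ we also have
\[
w_Y=\nabla\times(\Lie_YA+P_Y),\qquad P_Y=V\times\int_0^1(1-s)Y_s\,ds .
\]
\end{lem}

\begin{proof}
The first formula follows from $\partial_s\Phi_{s*}Y=Y_s$. If $Y\in\{T,B\}$, then $Y_s$ is divergence free, so $\partial_sY_s=[Y_s,V]=\nabla\times(V\times Y_s)$. Now use $\int_0^1Y_s\,ds=Y_0+\int_0^1(1-s)\partial_sY_s\,ds$.
\end{proof}

Angles $\theta$ range over $\R/2\pi\mathbb Z$. We denote the mean over the angles by $\langle\cdot\rangle$, and the primitive with zero mean by $\partial_\theta^{-1}$.

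\begin{lem}\label{l:osc}
Let $F(x,t,\theta)$ be a matrix field with zero mean, let $k=\nabla\omega\ne0$, and let $\mu>0$. Define $F^\sharp$ by replacing each row $q$ of $F$ with
\[
q^\sharp=\frac{(q\cdot k)k}{|k|^2}-\frac1\mu\nabla_x\times\frac{\partial_\theta^{-1}q\times k}{|k|^2}.
\]
Then $F^\sharp$ has zero mean, and $F$ and $F^\sharp$ have the same divergence after the substitution $\theta=\mu\omega$.
\end{lem}

\begin{proof}
After the substitution, $q-q^\sharp$ is the curl of $\mu^{-1}|k|^{-2}\partial_\theta^{-1}q\times k$.
\end{proof}

\section{The proof of Proposition \ref{p:step}}\label{s:step}

\subsection{Parameters}

For a large integer $n$ put
\[
\varepsilon=L^{-\beta},\qquad \lambda=L^{1-\eta},\qquad K=L^{2/n}.
\]
Since $1/3\le\beta\le1-\eta$, we have
\begin{equation}\label{e:param}
\norm N_\X\le\varepsilon^2,\qquad K^{-n}\le\varepsilon^2,\qquad \varepsilon^3\le\lambda^{-1}\le\varepsilon .
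\end{equation}
We use two notations for the bound $\norm f_{\X/\Lambda}\le\Lambda\varrho$:
\begin{itemize}
\item $f=O(\varrho)$ means that it holds with $\Lambda=\Gamma^C$, where $C$ may depend on $n$;
\item $f=\tO(\varrho)$ means that it holds with $\Lambda=K^c$, where $c$ is an absolute constant.
\end{itemize}
For functions which also depend on angles, the angle derivatives are added to $\X$. By Lemma \ref{l:gevrey}, both kinds of bound multiply under products and are preserved by the members of $\X$ and by $B=bZ$.

The two recursions of length $n$ below lose only powers of $\Gamma$. The notation $\tO$ is used a fixed number of times. We may therefore choose $n=n(\eta)$ so that $K^c\le L^{\eta/4}$ for every exponent $c$ which occurs. We then take $\ell$ so small that $\Gamma^C\le K$ for every exponent $C$ which occurs.

We write $F_1\simeq F_2$ if $\nabla\cdot(F_1-F_2)$ is a gradient. All formulas below commute with $G$, so equivariance is preserved throughout.

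\begin{lem}\label{l:flow}
Let $V$ and $Y$ be time-dependent vector fields in the variables $(x,\theta)$. Suppose that $V$ is supported over $\Omega_2$, that $V=\tO(\varrho)$ with $\varrho\le\varepsilon$, and that $Y=\tO(\varrho')$. Then the flow of $V$ satisfies, uniformly in $|s|\le1$,
\[
\Phi_{s*}Y=Y+\tO(\varrho\varrho'),\qquad \Phi_{s*}Y=Y+s[Y,V]+\tO(\varrho^2\varrho').
\]
The first estimate also holds for scalars. Both are local.
\end{lem}

\begin{proof}
Work in the chart centred at a point of the support of $V$, and use \eqref{e:equiv}. After a dilation of the coordinates by a suitable power $K^c$, the field $V$ is Gevrey bounded and small, because $K^{2c}\varrho\ll1$. By Lemma \ref{l:gevrey}(iii) and (iv), composition with $\Phi_s$ preserves $\tO$ bounds. The Cartesian Jacobian matrix of $\Phi_s$ in $(x,\theta)$ solves a linear differential equation in $s$ with coefficient $(D_{x,\theta}V)\circ\Phi_s=\tO(\varrho)$. By the same argument it is $\tO(1)$. Hence push-forward by $\Phi_s$ preserves $\tO$ bounds. Now apply Taylor's formula, using $\partial_s\Phi_{s*}Y=\Phi_{s*}[Y,V]$.
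\end{proof}

\subsection{The amplitudes}\label{s:amp}

We shall see in \S\ref{s:fast} that a wave with displacement amplitude $\xi$ produces the mean stress
\[
S[\xi]=\tfrac12[T,\xi]\otimes[T,\xi]-\tfrac\kappa2[B,\xi]\otimes[B,\xi]+\tfrac14\M\big(\xi\times[T,\xi],\,\xi\times[B,\xi]\big).
\]
We now construct amplitudes with disjoint supports whose stresses cancel $N$ on average.

In the $j$-th chart put $\omega_j=y_1+y_4$. Then $T\omega_j=1$, $Z\omega_j=0$ and $\frac12\le|\nabla\omega_j|\le2$. Let $\mu_j=K^{c(j)}$ and $\mu_*=K^{c_0+1}$. Choose periodic functions $g_0,g_1$ with disjoint supports and $\langle g_0^2\rangle=\langle g_1^2\rangle=1$. Choose also periodic functions $f_{im}$, for $1\le i\le6$ and $0\le m<n$, with pairwise disjoint supports and $\langle(f_{im}')^2\rangle=2$.

Let $\zeta_1,\dots,\zeta_6$ be the vectors $(1,\pm1,0)$, $(1,0,\pm1)$, $(0,1,\pm1)$. The matrices $\zeta_i\otimes\zeta_i$ form a basis of the symmetric matrices. Let $\gamma_i$ be the dual basis. Then $\gamma_i(I)=1/4$, and $\gamma_i(E^{-1}E^{-\top})\ge1/5$ in every chart.

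Starting from $N_0=N$, we define stresses $N_m=O(\varrho_m)$, where $\varrho_m=K^{-m}\varepsilon^2$. Given $N_m$ with $m<n$, let $R_m=O(\varrho_m)$ be its symmetric replacement from Lemma \ref{l:sym}. Put $p_m=\Gamma^C\varrho_m$ with $C$ large. For every cell $U_j$ which meets $\supp R_m$ and for $\nu=(j,i,m)$ define, in the $j$-th chart,
\[
a_\nu=\chi_j\,\gamma_i\big(E^{-1}(p_mI-R_m)E^{-\top}\big)^{1/2}E\zeta_i .
\]
The radicand is at least $p_m/10$, so $a_\nu=O(\varrho_m^{1/2})$. Furthermore,
\begin{equation}\label{e:decomp}
R_m+\sum_{j,i}a_\nu\otimes a_\nu=p_m\sum_j\chi_j^2\,I\simeq0 .
\end{equation}
Let $\phi_\nu=l_1y_1+l_2y_2$, where $(l_1,l_2,0)$ is a unit vector orthogonal to $\zeta_i$. Put
\begin{equation}\label{e:xi}
\xi_\nu=\mu_*^{-1}f_{im}(\mu_*\omega_j)\,H_j\,a_\nu,\qquad H_j=g_1(\mu_j\omega_j)\prod_{j'\sim j}g_0(\mu_{j'}\omega_{j'}).
\end{equation}
Then $\frac12\le|\nabla\phi_\nu|\le2$ and
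\begin{equation}\label{e:phase}
T\phi_\nu=Z\phi_\nu=\xi_\nu\cdot\nabla\phi_\nu=0,\qquad \xi_\nu=\tO(\varepsilon).
\end{equation}
The supports of the $\xi_\nu$ are pairwise disjoint. Within one cell this is due to the $f_{im}$. For $j'\sim j$ it is due to the factors $g_1(\mu_j\omega_j)$ in $H_j$ and $g_0(\mu_j\omega_j)$ in $H_{j'}$.

Regard the arguments of the periodic functions in \eqref{e:xi} as independent angles. Their frequencies are distinct powers of $K$. On functions of these angles, $B$ does not act on the angles. The field $T$ acquires a term $\mu\partial_\theta$ for each angle $\theta$ of frequency $\mu$. Hence
\begin{gather*}
[T,\xi_\nu]=f_{im}'H_ja_\nu+O(K^{-1}\varrho_m^{1/2}),\qquad [B,\xi_\nu]=O(\mu_*^{-1}\varrho_m^{1/2}),\\
\xi_\nu\times[Y,\xi_\nu]=\mu_*^{-2}f_{im}^2H_j^2\,a_\nu\times[Y,a_\nu]=O(\mu_*^{-2}\varrho_m)\qquad(Y=T,B).
\end{gather*}
The operator $\M$ costs at most one factor $\mu_*$. Thus $S[\xi_\nu]$ is obtained by substituting the phases into a function
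\[
S_\nu=\tfrac12(f_{im}')^2H_j^2\,a_\nu\otimes a_\nu+O(\varrho_{m+1})
\]
of $(x,t)$ and the angles. We close the recursion by setting
\[
N_{m+1}=\sum_{j,i}\big(\langle S_\nu\rangle-a_\nu\otimes a_\nu\big)=O(\varrho_{m+1}).
\]
By \eqref{e:decomp}, $N_m+\sum_{j,i}\langle S_\nu\rangle\simeq N_{m+1}$. Summing over $m<n$ and using \eqref{e:param}, we obtain
\begin{equation}\label{e:mean}
N+\sum_\nu\langle S_\nu\rangle\simeq N_n=O(\varepsilon^4).
\end{equation}

In the original variables, each round enlarges the support by at most $3\Gamma^{-3}$ in space and $\tau$ in time. For $\Gamma\ge3n$, the union $\mathcal U$ of the cells which have been used therefore lies in the set in Proposition \ref{p:step}(ii). All deformations and error terms below are supported in $\mathcal U$.

\subsection{The slow deformation}

Next we remove the difference between $S[\xi_\nu]$ and its mean.

\begin{lem}\label{l:corrector}
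There is $A=\tO(\varepsilon^2)$, supported in $\mathcal U$, such that
\[
\M(\Lie_TA,\Lie_BA)+\sum_\nu\big(S[\xi_\nu]-\langle S_\nu\rangle\big)\simeq\tO(\varepsilon^4).
\]
\end{lem}

\begin{proof}
Fix $\nu$ and order its angles $\theta_1,\theta_2,\dots$ by increasing frequency. Let $S^r$ be the mean of $S_\nu$ over the angles after $\theta_r$. Then $S_\nu-\langle S_\nu\rangle=\sum_{r\ge1}(S^r-S^{r-1})$. In the $r$-th term, substitute the phases for $\theta_1,\dots,\theta_{r-1}$ and write $\theta=\theta_r$. This gives a function $F(x,t,\theta)$ with zero mean, to be evaluated at $\theta=\mu\omega$. Here $\omega$ is one of the $\omega_j$, $\mu\ge K$, and the frequencies already substituted are at most $\mu/K$.

Let $O_\mu$ be defined like $O$, with the family $(K/\mu)\X\cup\{\partial_\theta\}$. Then $F=O_\mu(\varepsilon^2)$ by Lemma \ref{l:gevrey}(ii).

Suppose, more generally, that $F=O_\mu(\varrho)$ has zero mean. With $k=\nabla\omega$ put
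\[
g=\frac{k\times Fk}{|k|^2},\qquad \pi=-\frac{k\cdot Fk}{|k|^2},\qquad A_F=\mu^{-2}\partial_\theta^{-2}g .
\]
Then $(F+J(g)+\pi I)k=0$. By Lemma \ref{l:osc}, $F+J(g)\simeq O_\mu(\varrho/K)$ after the substitution $\theta=\mu\omega$. On functions of $(x,t,\theta)$, the operator $\Lie_T$ acts as $\mu\partial_\theta$ plus an operator which costs a factor $\mu/K$, while $\Lie_B$ costs only $\mu/K$. Hence $\M(\Lie_TA_F,\Lie_BA_F)=J(g)+O_\mu(\varrho/K)$, and so
\[
F+\M(\Lie_TA_F,\Lie_BA_F)\simeq F_1=O_\mu(\varrho/K).
\]
All operations used are linear and local in $(x,t)$, with coefficients independent of $\theta$. Thus $F_1$ has zero mean and is supported in the same cell.

Repeat this $n$ times and add the potentials. The remainder is $O_\mu(\varepsilon^4)$. Since $\mu\le K^{c_0+1}$, the substitution $\theta=\mu\omega$ turns $O_\mu$ bounds into $\tO$ bounds. Finally sum over $r$ and $\nu$. At any point the number of non-zero terms is bounded in terms of $n$.
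\end{proof}

Deform along $\nabla\times A$, and mark the new objects with a tilde. Lemmas \ref{l:deform} and \ref{l:flow} give $w_Y=\tO(\varepsilon^2)$ for $Y=T,Z,B$, and $P_Y=\tO(\varepsilon^4)$. By \eqref{e:increment}, the new stress can be taken to be
\[
\tilde N=N+\M(\Lie_TA,\Lie_BA)+\tO(\varepsilon^4).
\]
Push $\xi_\nu$ and $\phi_\nu$ forward by the same map. The relations \eqref{e:phase} and the disjointness of the supports persist. Moreover $\tilde\xi_\nu=\xi_\nu+\tO(\varepsilon^3)$ and $\tilde\phi_\nu=\phi_\nu+\tO(\varepsilon^2)$. Consequently $\tilde S[\tilde\xi_\nu]=S[\xi_\nu]+\tO(\varepsilon^4)$, where $\tilde S$ is formed with $\tilde u$ and $\tilde B$. Together with \eqref{e:mean} and Lemma \ref{l:corrector}, this yields
\begin{equation}\label{e:prepared}
\tilde N+\sum_\nu\tilde S[\tilde\xi_\nu]\simeq\tO(\varepsilon^4).
\end{equation}

\subsection{The fast deformation}\label{s:fast}

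In this subsection we omit the tildes on the fields. The symbol $\tO$ keeps its meaning. The deformed $T$, $Z$ and $B$ still preserve $\tO$ bounds, and $Du$, $DZ$, $DB$ and $b$ are $\tO(1)$.

Since the supports are disjoint, we can treat each wave separately and drop the index $\nu$. Put $k=\nabla\phi$ and $A=\lambda^{-1}|k|^{-2}\sin(\lambda\phi)\,\xi\times k$. We deform along
\[
V=\nabla\times A=\cos\theta\,\xi+\frac{\sin\theta}\lambda\,\nabla\times\frac{\xi\times k}{|k|^2},\qquad \theta=\lambda\phi .
\]
From now on, $\tO$ bounds refer to functions of $(x,t,\theta)$ before the substitution $\theta=\lambda\phi$.

The \emph{lift} of a spatial field $W(x,t,\theta)$ is $\hat W=W\cdot\nabla_x+\lambda(W\cdot k)\partial_\theta$. The lifts are exactly the fields without $t$-component which are tangent to all graphs $\theta=\lambda\phi+\mathrm{const}$. By \eqref{e:phase}, the fields $T$, $Z$ and $B$ are also tangent to these graphs. Brackets and push-forwards can therefore be computed for the lifts and then restricted to $\theta=\lambda\phi$, and the results are again lifts.

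As $\xi\cdot k=0$, we have $\hat V=\tO(\varepsilon)$. Hence $[Y,\hat V]=\tO(\varepsilon)$ for $Y\in\{T,Z,B\}$. Both fields change sign under $\theta\mapsto\theta+\pi$. By Lemma \ref{l:flow}, the fields $Y_s$ of Lemma \ref{l:deform} satisfy
\begin{equation}\label{e:Ys}
\hat Y_s=\tO(\varepsilon),\qquad Y_s=\cos\theta\,[Y,\xi]+sY^{(2)}+\tO(\varepsilon/\lambda+\varepsilon^3),
\end{equation}
where $Y^{(2)}=\tO(\varepsilon^2)$ is invariant under $\theta\mapsto\theta+\pi$. In particular,
\begin{equation}\label{e:w}
\hat w_Y=\tO(\varepsilon),\qquad w_Y\cdot k=\tO(\varepsilon/\lambda).
\end{equation}
Now let $Y\in\{T,B\}$. The product of $\cos\theta$ and $Y^{(2)}$ has zero mean, and $\varepsilon^4\le\varepsilon/\lambda$. So \eqref{e:Ys} gives
\begin{align*}
\langle w_Y\otimes w_Y\rangle&=\tfrac12[Y,\xi]\otimes[Y,\xi]+\tO(\varepsilon/\lambda),\\
\langle P_Y\rangle&=\tfrac14\,\xi\times[Y,\xi]+\tO(\varepsilon/\lambda).
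\end{align*}

It remains to treat the oscillating parts. By \eqref{e:w} and Lemma \ref{l:osc},
\[
w_Y\otimes w_Y-\langle w_Y\otimes w_Y\rangle\simeq\tO(\varepsilon^2/\lambda).
\]
Both factors of the cross product $P_Y$ have a component $\tO(\varepsilon/\lambda)$ along $k$, so $k\times P_Y=\tO(\varepsilon^2/\lambda)$. Therefore $P_Y-\langle P_Y\rangle=qk+\tO(\varepsilon^2/\lambda)$ for a scalar $q=\tO(\varepsilon^2)$ with zero mean. After the substitution, $qk$ differs from the gradient of $\lambda^{-1}\partial_\theta^{-1}q$ by $\tO(\varepsilon^2/\lambda)$. Also $\Lie_YA=\tO(\varepsilon/\lambda)$, because $Y\phi=0$. Lemma \ref{l:deform} now shows that
\[
w_Y=\nabla\times A_Y,\qquad A_Y=\tfrac14\,\xi\times[Y,\xi]+\tO(\varepsilon/\lambda).
\]
The operator $\M$ differentiates only along $T$ and $B$, so it loses no factor $\lambda$. We conclude that
\[
\M(A_T,A_B)+w_T\otimes w_T-\kappa\,w_B\otimes w_B\simeq S[\xi]+\tO(\varepsilon/\lambda).
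\]
Perform this deformation for every $\nu$. By \eqref{e:increment} and \eqref{e:prepared}, we obtain a subsolution $(u',Z',b',N')$ with
\begin{equation}\label{e:newstress}
N'=\tO(\varepsilon/\lambda).
\end{equation}

\subsection{The new scales}

Near $\supp\tilde\xi_\nu$, the new fields are functions of $(x,t,\theta)$ evaluated at $\theta=\lambda\tilde\phi_\nu$. Elsewhere they do not involve $\theta$. The total increments $u'-u$, $Z'-Z$ and $B'-B$ are $\tO(\varepsilon)$, and $b'=\tO(1)$. A full derivative costs a factor $\lambda$, and $\varepsilon\lambda\ge1$. Hence
\begin{equation}\label{e:newgrad}
Du',\ DZ',\ DB'=\tO(\varepsilon\lambda)=\tO(L^{1-\beta-\eta}).
\end{equation}

In the present units, $\X'$ consists of $L^{-1}\partial_i$, $L^{\alpha-1-2\eta}T'$ and $L^{\beta-1}Z'$. On functions of $(x,t,\theta)$ these act as
\[
L^{-1}(\partial_i+\lambda k_i\partial_\theta),\qquad L^{\alpha-1-2\eta}(\tilde T+\hat w_T),\qquad L^{\beta-1}(\tilde Z+\hat w_Z).
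\]
By \eqref{e:w}, these are combinations of $\X\cup\{\partial_\theta\}$ with coefficients $\tO(L^{-\eta})$. So if $f=\tO(\varrho)$, then Lemma \ref{l:gevrey}(ii) gives
\[
|X_I'f|\le K^c\varrho\,(K^cL^{-\eta})^{|I|}|I|!^2
\]
for all words in $\X'$. In particular $\norm f_{\X'}\le L^\eta\varrho$.

Applied to \eqref{e:newgrad}, this gives the three gradient bounds in Definition \ref{d:scales}, since $\alpha\le\beta$. It also gives the bound on $b'$ for non-empty words, and $\sup|b'|=\sup|b|\le1$. The inequalities $\ell'\le\tau'\le\sigma'\le(\log(1/\ell'))^{-4}$ follow from $2\eta\le\alpha\le\beta<1$ for small $\ell$. Thus the new subsolution has the stated scales.

By \eqref{e:newstress} and $2\alpha+\beta=1$,
\[
\norm{N'}_{\X'}\le L^{2\eta-1-\beta}\le L^{-2\beta(1+\eta)}L^{-2\alpha+4\eta}.
\]
In the original units this is (i). Property (ii) was checked in \S\ref{s:amp}. Finally, the increments are bounded by $K^c\varepsilon$, and their derivatives along $\X$ by $K^c\varepsilon L$. Return to the original units and use $\partial_t=T-u\cdot\nabla$, $|u|\le2$ and $\ell\le\tau$. Since $K^c\varepsilon\ll\Gamma^{-2}$, we obtain (iii). This proves Proposition \ref{p:step}.\qed

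\section{Magnetic fields along a Peano curve}\label{s:peano}

This section contains the kinematic part of the proof. The index $n$ now counts the stretching steps, and all constants are independent of it. The $n$-th step is described in coordinates dilated by $3^n$.

\begin{prop}\label{p:kin}
For all large $n$ there are equivariant, Gevrey bounded fields $A^n,Z^n,b^n$ on $\R^3\times\R$ with the following properties, where $v^n=\nabla\times A^n$ and $B^n=b^nZ^n$.
\begin{enumerate}[\upshape(i)]
\item $\supp A^n\subset3^n\Omega_0\times[\frac13,\frac23]$ and $\supp b^n\subset3^n\Omega_0\times\R$.
\item $|b^n|\le1$, $b^n(\cdot,0)\not\equiv0$, and $|Z^n|\ge1/C$ on $3^n\Omega_3\times\R$.
\item The vector field $Z^n$ and the scalar $b^n$ are transported by the flow of $v^n$. Moreover $\nabla\cdot B^n=0$ and $Z^n\cdot\nabla b^n=0$.
\item $B^{n+1}(3x,0)=3B^n(x,1)$.
\end{enumerate}
\end{prop}

We first construct the axis of the tube, and then the field around it.

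\subsection{The curves}

\begin{lem}\label{l:curves}
There are maps $c_n\colon[0,27^n]\times\R\to3^nQ$, $n\ge0$, whose first derivatives are Gevrey bounded, such that:
\begin{enumerate}[\upshape(i)]
\item $|c_n(s,t)-c_n(s',t)|\ge\min\{1,|s-s'|\}/C$.
\item $\partial_tc_n=0$ for $t\notin[\frac13,\frac23]$, and $c_{n+1}(27s,0)=3c_n(s,1)$.
\item For each $s$, at least one Cartesian component of $\partial_sc_n(s,0)$ vanishes.
\end{enumerate}
\end{lem}

\begin{proof}
For each ordered pair of distinct faces of a unit cube, fix a \emph{standard arc}, parametrised by $[0,1]$, from the centre of the first face to the centre of the second. It is a segment if the faces are opposite, and a planar rounded right angle if they are adjacent. It is regular and Gevrey. Near its ends it is a normal line with unit speed.

A \emph{chain} is a sequence of distinct lattice cubes, each with an entry face and a different exit face, such that each exit face is the next entry face. Concatenating the standard arcs of a chain gives an embedded Gevrey curve.

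We claim that each cube of a chain can be refined into a chain through all its $27$ subcubes, which starts and ends at the centres of the same faces and whose curve is unknotted. Label the subcubes by $\{-1,0,1\}^3$, and assume that the entry face is the bottom one. Let $\Sigma$ be the planar spiral
\[
(0,0),\ (0,-1),\ (-1,-1),\ (-1,0),\ (-1,1),\ (0,1),\ (1,1),\ (1,0),\ (1,-1).
\]
First follow $\Sigma$ in the bottom layer. Up to a rotation there are two cases.
\begin{itemize}
\item The exit face is the top one. Go up one step, cross the middle layer row by row to $(-1,1,0)$, go up again, and follow $-\Sigma$ backwards to $(0,0,1)$.
\item The exit face is the one next to $(1,0,0)$. Go up two steps, follow $\Sigma$ backwards to $(0,0,1)$, go down one step, and follow $\Sigma$ until $(1,0,0)$.
\end{itemize}
Close the curve by a descending arc on the boundary of the cube. In both cases, after a small perturbation, the height has only one local maximum on the resulting knot. Hence the knot is trivial, and the claim follows.

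Parametrise the refined curve by $[0,1]$, giving equal time to each subcube. Its speed near the ends is $9$. Since it is unknotted, it is joined to the standard arc by a smooth isotopy $\gamma(s,t)$ of embedded arcs which meet the boundary of the cube only at their ends. We arrange that $\gamma$ is the standard arc for $t\le2/5$ and the refined curve for $t\ge3/5$. We also arrange that near $s=0,1$ it runs along the normal line with speed $1+8\vartheta(t)$, where $\vartheta$ is one fixed Gevrey step function.

Thus $\gamma$ is already Gevrey outside a compact subset of $(0,1)\times(\frac13,\frac23)$. Let $\chi$ be a cutoff in this rectangle which equals $1$ near that subset. Replace $\gamma$ by $(1-\chi)\gamma+\chi\gamma_r$, where $\gamma_r$ is a mollification. For small $r$ the result is a Gevrey isotopy with the same properties, constant in $t$ outside $[\frac13,\frac23]$. We fix one such isotopy for each pair of faces.

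Start with the chain consisting of $Q$ with two opposite faces. Refine it $n$ times and dilate by $3^n$. Let $c_n$ be the concatenation of the model isotopies along the resulting chain of $27^n$ unit cubes. The pieces fit smoothly because their speeds agree near the junctions. Properties (ii) and (iii) hold by construction.

There are only finitely many models, which gives the Gevrey bounds. Arcs in non-consecutive cubes are disjoint, and two touching cubes have only finitely many configurations. So (i) follows by compactness.
\end{proof}

\subsection{The proof of Proposition \ref{p:kin}}

We omit the index $n$ where possible. Let $\mathbf t$ be the unit tangent of $c$. Choose a normal frame such that $(\nu_1,\nu_2,\mathbf t)$ is a positive orthonormal basis, by parallel transport first in $s$ at $t=0$ and then in $t$. This frame is Gevrey bounded. By Lemma \ref{l:curves}(i), the map
\[
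(z,s)\mapsto c+z_1\nu_1+z_2\nu_2
\]
is an embedding for $|z|<1/C$. Its Jacobian is $|\partial_sc|(1-\varkappa\cdot z)$, where $\varkappa_i=\nu_i\cdot\partial_s^2c/|\partial_sc|^2$. Regard $z$ as a complex number and put
\begin{equation}\label{e:y}
y=|\partial_sc|^{1/2}e^{i(\varkappa_2z_1-\varkappa_1z_2)}z .
\end{equation}
In polar coordinates one finds $\det(\partial y/\partial z)=|\partial_sc|(1-\varkappa\cdot z)$. Hence $\Theta_t\colon(y,s)\mapsto x$ is a volume-preserving embedding of $\{|y|<6\rho\}\times(0,27^n)$, for some fixed $\rho>0$. The first derivatives of $\Theta$ and of its inverse are Gevrey bounded, jointly in $t$. For large $n$ the image, which we call the tube, lies in $3^n\Omega_0$, and its four images under $G$ are disjoint.

Let $Y$ be the push-forward of $y_1\partial_{y_2}-y_2\partial_{y_1}$ under $\Theta_t$. It is tangent to the normal discs of the curve. Fix a non-zero bump function $g$, supported in $(2\rho,3\rho)\times(\frac13,\frac23)$, with $|g|\le1$. Put
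\[
b=g(|y|,27^{-n}s),\qquad B=bY .
\]
Then $Yb=0$ and $\nabla\cdot B=0$.

A change of the normal frame rotates $y$ by an angle which depends only on $(s,t)$. So $b$ and $Y$ depend only on the parametrised curve. If $c(s)$ is replaced by $3c(s/27)$, then $z$, $\varkappa$ and $|\partial_sc|$ are multiplied by $3$, $1/3$ and $1/9$. Thus \eqref{e:y} is unchanged, and Lemma \ref{l:curves}(ii) gives (iv).

The field $\partial_t\Theta_t\circ\Theta_t^{-1}$ is divergence free in the tube. Apply the homotopy formula for the contraction $(y,s)\mapsto(ry,s)$, $0\le r\le1$, to the corresponding closed two-form. Since two-forms vanish on the axis, this gives a vector potential. The potential is Gevrey bounded and vanishes for $t\notin[\frac13,\frac23]$. Let $A$ be its product with a cutoff which is compactly supported in the tube and equals $1$ near $\supp b$. The flow of $v=\nabla\times A$ agrees with $\Theta_t\circ\Theta_0^{-1}$ near $\supp b(\cdot,0)$. It therefore transports $b$ and $B$.

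It remains to extend $Y$ to a direction field without zeros. Let $e(x)$ be the product of $x$ with a radial bump function which equals $1$ on $\Omega_3$. Choose fixed cutoffs $\chi_1,\chi_2$ of $(|y|,27^{-n}s)$, with values in $[0,1]$ and compact support in the tube, such that
\[
\chi_1=1\text{ near }\supp b,\qquad \chi_1=0\text{ for }|y|\le\rho,\qquad \chi_2=1\text{ on }\supp\chi_1 .
\]
At $t=0$ put
\[
Z=\chi_1Y+(\chi_2-\chi_1)\mathbf t+(1-\chi_2)\,e(3^{-n}x).
\]
Where $\chi_1>0$, this is a convex combination of the orthogonal vectors $Y$ and $\mathbf t$, whose lengths are bounded below. In the rest of the tube it is a convex combination of $\mathbf t$ and $e$. There all components of $e$ exceed $3$, while one component of $\mathbf t$ vanishes by Lemma \ref{l:curves}(iii). Hence $|Z|\ge1/C$ on $3^n\Omega_3$.

Define $Z$ at other times by transport along $v$. By Lemma \ref{l:gevrey}, it remains Gevrey bounded and bounded below. It agrees with $Y$ near $\supp b$, so $B=bZ$ and $Zb=0$. Finally, copy the construction to the other three tubes by the action of $G$. As $e$ is equivariant, this gives equivariant fields with all the stated properties.\qed

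\section{The proof of Theorem \ref{t:main}}

\subsection{One stretching step}

Fix $\delta=(1-\beta)/5$. For large $n$ put $d=3^{-n}$ and $\Delta_n=d^\delta$. Define
\[
A_n=\frac{d^2}{\Delta_n}A^n,\qquad Z_n=dZ^n,\qquad b_n=b^n,
\]
where the right-hand sides are evaluated at $(x/d,t/\Delta_n)$. Set
\begin{gather*}
v_n=\nabla\times A_n,\qquad B_n=b_nZ_n,\qquad u_n=v_n+B_n,\\
N_n=J(\partial_tA_n)+v_n\otimes v_n+2v_n\otimes B_n .
\end{gather*}
Since $Z_n\cdot\nabla b_n=0$, we have $[B_n,Z_n]=0$ and $B_n\cdot\nabla b_n=0$. Hence $Z_n$ and $b_n$ are transported by $u_n$ as well as by $v_n$. The identity $\partial_tB_n=\nabla\cdot(v_n\otimes B_n-B_n\otimes v_n)$ gives $\F(u_n,B_n)=\nabla\cdot N_n$. So $(u_n,Z_n,b_n,N_n)$ is a subsolution, and its stress is supported in $\Omega_0\times[\Delta_n/3,2\Delta_n/3]$.

We check the hypotheses of Theorem \ref{t:dyn} with
\[
\ell=d^{1+2\delta},\qquad \tau=d^{4\delta},\qquad \sigma=d^\delta .
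\]
For large $n$ we have $\ell\le\tau\le\sigma\le\Gamma^{-4}$. In the variables $(x/d,t/\Delta_n)$, the coefficients of the fields in $\X$ are $d^\delta$ times Gevrey bounded functions. The same is true of $\tau Du_n$, $\sigma DZ_n$ and $\sigma DB_n$. By Lemma \ref{l:gevrey}(ii), a word of length $k$ in $\X$, applied to a Gevrey bounded function of these variables, is at most $C(Cd^\delta)^kk!^2$. As $|b_n|\le1$, the subsolution has scales $(\ell,\tau,\sigma)$ for large $n$. Furthermore $|u_n|,|Z_n|\le1$, and
\begin{gather*}
|Z_n|\ge d/C\ge2\ell/\sigma\quad\text{on }\Omega_3\times\R,\\
\norm{N_n}_\X\le Cd^{2-2\delta}=Cd^{2\delta}(\ell/\tau)^2\le\ell^\delta(\ell/\tau)^2 .
\end{gather*}

Theorem \ref{t:dyn} yields a weak solution $(u_n^*,B_n^*)$ supported in $\overline{\Omega_1}\times\R$. Write $\bar B_n=B_n(\cdot,0)$. Since $\Gamma\tau\ll\Delta_n$, Proposition \ref{p:kin}(iv) shows that
\begin{equation}\label{e:ends}
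u_n^*=B_n^*=\bar B_n\quad\text{for }t\le\tfrac14\Delta_n,\qquad
u_n^*=B_n^*=\bar B_{n+1}\quad\text{for }t\ge\tfrac34\Delta_n .
\end{equation}
By scaling, $\norm{u_n}_{C^\alpha}\le Cd^{1-\alpha-\delta}$ and $\norm{B_n}_{C^\beta}\le Cd^{1-\beta}$ in space-time. Since $1-\alpha\ge1-\beta=5\delta$, both $\ell^{1-\alpha}/\tau$ and $\ell^{1-\beta}/\sigma$ are at most $d^\delta$. Therefore
\begin{equation}\label{e:small}
\norm{u_n^*}_{C^{\alpha'}(\R^4)}+\norm{B_n^*}_{C^{\beta'}(\R^4)}\le C_{\alpha',\beta'}\,3^{-n\delta}
\qquad(\alpha'<\alpha,\ \beta'<\beta).
\end{equation}

\subsection{Completion of the proof}

Let $n_0$ be so large that the above applies to all $n\ge n_0$. Put $t_{n_0}=0$, $t_{n+1}=t_n+\Delta_n$ and $t_*=\lim t_n<\infty$. Define
\[
(u,B)(x,t)=(u_n^*,B_n^*)(x,t-t_n)\quad\text{for }t_n\le t\le t_{n+1},
\]
and $(u,B)=0$ for $t\ge t_*$. By \eqref{e:ends}, the pieces agree near the junctions. The bounds \eqref{e:small} are summable, so $u\in C^{\alpha'}$ and $B\in C^{\beta'}$ on $\R^3\times[0,\infty)$. The pair is continuous and solves the equations on both sides of $t=t_*$. It is therefore a weak solution for $t>0$, and it equals $(\bar B_{n_0},\bar B_{n_0})$ for small $t$.

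Replace $g$ by $-g$ in \S\ref{s:peano}, increasing $n_0$ beforehand if necessary. This gives a second solution $(u^-,B^-)$, which starts from $(-\bar B_{n_0},-\bar B_{n_0})$. The equations are invariant under the simultaneous change of sign of $u$, $B$ and $t$. So we may set
\[
(u,B)(x,t)=-(u^-,B^-)(x,-t)\qquad\text{for }t<0 .
\]
The result is a weak solution with the required regularity, supported in $\overline{\Omega_1}\times[-t_*,t_*]$. Near $t=0$ it is the smooth steady state $u=B=\bar B_{n_0}$. There its total energy and cross helicity both equal $\int|\bar B_{n_0}|^2dx>0$, while both vanish for $|t|\ge t_*$.\qed

\appendix

\section{Gevrey estimates along vector fields}\label{s:app}

The following facts are classical for coordinate derivatives; see \cite{Kom} for (iv). We include the proofs because we need non-commuting fields and uniform constants. Here $C$ depends only on the dimensions, the number of fields and the Gevrey constants in the hypotheses.

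\begin{lem}\label{l:gevrey}\hfill
\begin{enumerate}[\upshape(i)]
\item $\norm{fg}_\X\le3\norm f_\X\norm g_\X$, and $\norm{Xf}_{\X/4}\le\norm f_\X$ for $X\in\X$.
\item Let $Y_1,\dots,Y_k$ be operators of the form $q_0+\sum_{X\in\X}q_XX$, whose scalar or matrix coefficients satisfy $\norm q_\X\le M$. Then
\[
|Y_1\cdots Y_kf|\le(CM)^kk!^2\norm f_\X .
\]
\item If $\norm{Xf}_\X\le1$ for all $X\in\X$, then $\norm{F\circ f}_{\X/C}\le\norm F_\partial$. If a diffeomorphism has Gevrey bounded differential and its Jacobian is bounded away from zero, then its inverse has Gevrey bounded differential.
\item Let $V$ be a Gevrey bounded vector field. The first derivatives of its flow $\Phi_s(z)$ are Gevrey bounded in $(z,s)$ for $|s|\le1$, as long as the trajectories stay in the domain. The same holds if $V$ depends on $s$ and on parameters.
\end{enumerate}
\end{lem}

\begin{proof}
Part (i) follows from the Leibniz rule, $\sum_j\binom kj^{-1}\le3$ and $(k+1)^2\le4^k$.

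For (ii), choose one summand in each $Y_j$, which can be done in $C^k$ ways. The $k'\le k$ chosen derivatives are distributed among $f$ and the $k$ coefficients. There are at most $4^k$ possible tuples of orders $(k_0,\dots,k_k)$, and each arises in at most $k'!/\prod k_j!$ ways. Each term is bounded by $M^k\norm f_\X\prod k_j!^2$. Now use $\prod k_j!\le k!$.

For the first claim in (iii), apply (ii) on the product space to the fields $X+Xf\cdot\partial$, which are tangent to the graph of $f$. For the second, note that the inverse of the Jacobian matrix is Gevrey bounded by the first claim. Its entries express the coordinate derivatives of the target through those of the source, so (ii) applies again.

For (iv), put $m(s)=\sum_{k=1}^{k_1}|D^k\Phi_s(z)|\,r^k/k!^2$, where $k_1$ is arbitrary. For positive integers $i_1,\dots,i_j$ we have $j!\,i_1!\cdots i_j!\le(i_1+\dots+i_j)!$. The Fa\`a di Bruno formula therefore gives
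\[
|m'|\le C\sum_{j\ge1}(Cm)^j,\qquad m(0)=r .
\]
For a small $r$ depending only on $C$, the function $m$ stays bounded on $|s|\le1$, independently of $z$ and $k_1$. This bounds the derivatives in $z$. Time and parameters can be added as further variables. Joint bounds in $s$ follow by regarding $\Phi_s$ as the time-one map of $sV$.
\end{proof}

\end{document}
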